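\documentclass[11pt, oneside]{article}
\usepackage[scale=0.70]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\B{\mathbf B}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\HH{\mathcal H}
\def\LL{\mathcal L}
\def\KK{\mathcal K}
\def\<{\langle}
\def\>{\rangle}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cov}{cov}

\title{A note on complex-hyperbolic lattices and median spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

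\begin{abstract}
Every lattice in $\mathrm{PU}(n,1)$ acts properly on a median space. We prove that for $n\ge 2$ no such action is cocompact. More generally, a nonelementary hyperbolic K\"ahler group which acts properly and cocompactly on a median space is, up to a finite kernel, a Fuchsian group. We also determine which uniform lattices in semisimple Lie groups admit such actions.
\end{abstract}

Median spaces are a common generalization of real trees, CAT(0) cube complexes with their $\ell^1$-metrics, and $L^1$-spaces. A metric space $Y$ is {\em median} if for all $a,b,c\in Y$ the intervals $I(a,b)$, $I(b,c)$, $I(a,c)$ have exactly one common point $m(a,b,c)$, where
\[
I(a,b)=\{y\in Y: d(a,y)+d(y,b)=d(a,b)\}.
\]
We call a group action {\em geometric} if it is isometric, metrically proper and cocompact.

By a theorem of Chatterji, Dru\c tu and Haglund \cite{CDH}, a countable group has a metrically proper isometric action on a median space exactly when it has the Haagerup property. This applies to all real-hyperbolic and complex-hyperbolic lattices. Chatterji and Dru\c tu \cite{CD} showed that uniform lattices in products of real hyperbolic spaces even act geometrically on median spaces, of infinite rank. They also showed that complex hyperbolic space is not at finite Hausdorff distance from a median space, so that their construction has no complex analogue. This leaves open whether a complex-hyperbolic lattice can act geometrically on some other median space. We answer this question.

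\begin{theorem}\label{thm:ball}
No lattice in $\mathrm{PU}(n,1)$, $n\ge 2$, acts geometrically on a median space.
\end{theorem}

No assumption is made on the rank or on the local structure of the median space. The restriction on $n$ is necessary, since closed hyperbolic surface groups act geometrically on CAT(0) square complexes. The theorem extends in two directions.

\begin{theorem}\label{thm:kahler}
Let $\Ga$ be the fundamental group of a compact K\"ahler manifold. Suppose that $\Ga$ is nonelementary word-hyperbolic and acts geometrically on a median space. Then $\Ga$ maps with finite kernel onto a uniform lattice in $\mathrm{PSL}(2,\R)$.
\end{theorem}

\begin{theorem}\label{thm:lattices}
Let $\mathbf G$ be a connected semisimple Lie group with trivial center and no compact factors. A uniform lattice in $\mathbf G$ acts geometrically on a median space if and only if every simple factor of $\mathbf G$ is locally isomorphic to $\mathrm{SO}(k,1)$ for some $k$.
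\end{theorem}

The ``if'' part of Theorem \ref{thm:lattices} is the result of \cite{CD}. For CAT(0) cube complexes, Theorem \ref{thm:kahler} is due to Delzant and Gromov \cite{DG}, and Delzant and Py \cite{DP} described all cubulable K\"ahler groups. Those proofs work with the stabilizers of hyperplanes. In a general median space the walls come in a continuous family, and their stabilizers may be trivial.

Our argument has a parallel in an idea of Dey and Kapovich \cite{DK}. For a discrete group $\Ga$ of automorphisms of the unit ball $\B^n\subset\C^n$ with critical exponent $\delta(\Ga)<2$, they sum the translates of the bounded plurisubharmonic function $|z|^2-1$. The resulting Poincar\'e series descends to $\B^n/\Ga$, where it has to be constant on compact connected subvarieties. We form Poincar\'e series over the halfspaces of a median space instead. They descend to a compact manifold, and this forces certain bounded functions attached to the halfspaces to be pluriharmonic. The exponent $2$ then reappears, because a positive pluriharmonic function cannot decay faster than the summand $1-|z|^2$: for a uniform lattice acting geometrically on a median space we obtain $2n=\delta(\Ga)\le 2$.

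The proof has two ingredients, Propositions \ref{prop:overlap} and \ref{prop:ph}. The first is a consequence of the compactness of intervals and is, as far as we know, new. The second is a version of the Bochner argument of Siu and Sampson \cite{Siu, Sampson}, in the form used for Hilbert space targets in \cite{KS, Mok}. Attaching harmonic functions to walls, and looking for compact level sets, are ideas from \cite{NR, DG}.

\begin{conjecture}\label{conj}
A K\"ahler group which acts geometrically on a median space has a finite index subgroup which maps with finite kernel onto a uniform lattice in $\mathrm{PSL}(2,\R)^k\times\R^{2l}$ for some $k,l\ge0$.
\end{conjecture}

The evidence for this conjecture is collected in Section \ref{sec:remarks}.

\section{Preliminaries}

This section contains the potential theory that we need. We write $\Delta=\dv\nabla$. On a complete manifold with Ricci curvature bounded below, all nonnegative harmonic functions $h$ satisfy the Harnack inequality
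\begin{equation}\label{eqn:harnack}
h(x)\le e^{C d(x,x')}h(x'),
\end{equation}
where $C$ depends only on the manifold.

\begin{defn}
A complete simply connected K\"ahler manifold is {\em admissible} if it has bounded geometry, is Gromov-hyperbolic, and the bottom of the spectrum of $-\Delta$ is positive.
\end{defn}

An admissible manifold is noncompact and has a minimal positive Green's function $G$. For every $r$, this function has a positive lower bound on $\{d(x,y)\le r\}$.

\begin{theorem}[Ancona \cite{A1}, {\cite[Ch. V]{A2}}]\label{thm:ancona}
Let $x,y$ be points of an admissible manifold with $d(x,y)\ge1$.
\begin{enumerate}[nolistsep]
\item $G(x,y)\le Ce^{-\alpha d(x,y)}$, where $C,\alpha>0$ depend only on the manifold.
\item If $p$ lies within distance $r$ of a geodesic from $x$ to $y$, then $G(x,y)\le C_r\,G(x,p)G(p,y)$, where $C_r$ depends only on $r$ and the manifold.
\end{enumerate}
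\end{theorem}

We will apply this to two examples.

\begin{example}[The ball]\label{ex:ball}
The ball $\B^n$ with its complex-hyperbolic metric is admissible. We normalize the metric so that $\cosh^2 d(0,z)=(1-|z|^2)^{-1}$; uniform lattices then have critical exponent $2n$. As $|z|\ra1$ we have (see \cite{Stoll})
\begin{equation}\label{eqn:green}
G(0,z)\asymp (1-|z|^2)^n\asymp e^{-2n\,d(0,z)}.
\end{equation}
On the other hand, a positive pluriharmonic function $\phi$ on $\B^n$ is harmonic on the complex disk through $0$ and $z$. The classical Harnack inequality in this disk gives
\begin{equation}\label{eqn:schwarz}
\phi(0)\ge \frac{1-|z|}{1+|z|}\,\phi(z)\ge \frac14(1-|z|^2)\,\phi(z).
\end{equation}
\end{example}

\begin{example}[Universal covers]\label{ex:cover}
Suppose that a compact K\"ahler manifold has nonelementary word-hyperbolic fundamental group. Then its universal cover is admissible. The bottom of the spectrum is positive by Brooks' theorem \cite{Brooks}, since the group is nonamenable.
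\end{example}

\section{Generalities on median spaces}

We refer to \cite{CDH} for the basic theory. A subset of a median space $Y$ is {\em convex} if it contains the interval between any two of its points. Intervals are convex. A {\em halfspace} is a convex subset with convex complement. Thus a halfspace contains $m(a,b,c)$ if and only if it contains at least two of the points $a,b,c$; we call this the {\em majority rule}. Let $\HH(a|b)$ denote the set of halfspaces which contain $b$ but not $a$.

\begin{theorem}[Chatterji--Dru\c tu--Haglund {\cite[Thm. 5.1]{CDH}}]
On the $\sigma$-algebra generated by the sets $\HH(a|b)$ there is an isometry-invariant measure $\nu$ such that $\nu(\HH(a|b))=d(a,b)$ for all $a,b\in Y$.
\end{theorem}

It follows that
\begin{equation}\label{eqn:symdiff}
\nu\big(\HH(a|b)\,\triangle\,\HH(a'|b')\big)\le 2d(a,a')+2d(b,b').
\end{equation}
The majority rule gives $\HH(m(a,u,y)\,|\,m(a,v,y))\subset\HH(u|v)$, so $m$ is $1$-Lipschitz in each variable.

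From now on, a finitely generated group $\Ga$ acts geometrically on $Y$. Then closed balls in $Y$ are compact. Moreover, given $L,r>0$, all balls of radius $L$ can be covered by the same finite number of balls of radius $r$. Choose a countable dense $\Ga$-invariant subset of $Y$, and let $\HH$ be the set of halfspaces which separate two of its points. By (\ref{eqn:symdiff}), each $\HH(a|b)$ is contained in $\HH$ up to a null set. We discard all other halfspaces. Then $(\HH,\nu)$ is $\sigma$-finite, and $\{H\in\HH:y\in H\}$ is measurable for every $y\in Y$.

\begin{lemma}\label{lem:chains}
There is $R>0$ such that any $a,b\in Y$ are joined by a chain $a=z_0,\dots,z_k=b$ with $d(z_{i-1},z_i)\le R$ and $\sum_i d(z_{i-1},z_i)=d(a,b)$. The orbit maps $\Ga\ra Y$ are quasi-isometries.
\end{lemma}

\begin{proof}
As $\Ga$ is finitely generated and acts cocompactly, there is $R$ such that any $a,b$ are joined by a chain $a=c_0,\dots,c_k=b$ with steps at most $R$. Put $z_0=a$ and $z_i=m(z_{i-1},c_i,b)$. Then $z_k=b$, and the lengths of the steps add up to $d(a,b)$ because $z_i\in I(z_{i-1},b)$. Since $z_{i-1}=m(z_{i-1},c_{i-1},b)$, we have $d(z_{i-1},z_i)\le d(c_{i-1},c_i)\le R$. The last assertion now follows by the \v Svarc--Milnor argument.
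\end{proof}

Fix $a,b\in Y$. For $y\in Y$ set
\begin{equation}\label{eqn:trace}
A_y=\{H\in\HH(a|b): y\in H\}=\HH(a\,|\,m(a,b,y)),
\end{equation}
and let $\LL(a,b)=\{A_y:y\in Y\}=\{\HH(a|u):u\in I(a,b)\}$.

\begin{lemma}\label{lem:lattice}
The family $\LL(a,b)$ is closed under finite unions and intersections. Up to null sets, it is closed under countable unions and intersections.
\end{lemma}

\begin{proof}
By the majority rule, $A_y\cup A_z=A_{m(b,y,z)}$ and $A_y\cap A_z=A_{m(a,y,z)}$. The interval $I(a,b)$ is compact, so by (\ref{eqn:symdiff}) the indicator functions of the members of $\LL(a,b)$ form a compact subset of $L^1(\nu)$. In particular, this subset is closed under monotone limits.
\end{proof}

The next proposition concerns a family of halfspaces all of which have mass about $\eta$ for some measure on $Y$. It says that they overlap substantially, however small $\eta$ is.

\begin{proposition}\label{prop:overlap}
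For all $\beta,L>0$ there is $c>0$ with the following property. Let $d(u,v)\le L$, and let $B\subset\HH(u|v)$ be measurable with $\nu(B)\ge\beta$. Let $\mu$ be a probability measure carried by a countable subset of $Y$, and suppose that $0<\eta\le\mu(H)\le3\eta$ for all $H\in B$. Then
\[
\mu\big\{y\in Y:\ \nu\{H\in B:y\in H\}\ge c\big\}\ge c\,\eta.
\]
\end{proposition}

\begin{proof}
Put $\lambda=\mu/\eta$. Let $S$ be the random set which contains each atom $y$ of $\mu$ independently with probability $1-e^{-\lambda(y)}$. It is almost surely finite. For $H\in B$, let $Z(H)=1$ if $S$ meets $H$, and $Z(H)=0$ otherwise. Since $S$ misses a set $E$ with probability $e^{-\lambda(E)}$, the covariance of $Z(H)$ and $Z(H')$ is
\[
\cov(H,H')=e^{-\lambda(H\cup H')}\big(1-e^{-\lambda(H\cap H')}\big).
\]
Therefore
\begin{equation}\label{eqn:cov}
0\le\cov(H,H')\le\min\{1,\lambda(H\cap H')\},\qquad \cov(H,H)\ge e^{-3}(1-e^{-3})>\tfrac1{25}.
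\end{equation}
Regard $\bar Z=Z-\E Z$ as a random vector in $L^2(B,\nu)$. Then $\E\|\bar Z\|^2\ge\tau$, where $\tau=\beta/25$.

By Lemma \ref{lem:lattice}, $Z$ is the indicator function of $B\cap\HH(u|w)$ for some $w\in I(u,v)$. The interval $I(u,v)$ is covered by $N=N(\beta,L)$ balls of radius $\tau/4$. By (\ref{eqn:symdiff}), there is a subspace $V\subset L^2(B,\nu)$ of dimension at most $N$ such that the squared distance from $\bar Z$ to $V$ is always at most $\tau/2$. The projection of $\bar Z$ to $V$ thus has mean square at least $\tau/2$. Hence some unit vector $g\in V$ satisfies
\[
\iint_{B\times B}\cov(H,H')\,g(H)g(H')\,d\nu\,d\nu=\E\Big(\int_B \bar Z g\,d\nu\Big)^2\ge\frac{\tau}{2N}.
\]
By the Cauchy--Schwarz inequality, $\iint\cov^2\ge\kappa$, where $\kappa=(\tau/2N)^2$.

Let $t(y)=\nu\{H\in B:y\in H\}$, so that $0\le t\le L$. By (\ref{eqn:cov}),
\[
\int t^2\,d\mu=\iint_{B\times B}\mu(H\cap H')\,d\nu\,d\nu\ge\kappa\eta,\qquad \int t\,d\mu=\int_B\mu(H)\,d\nu\le3L\eta.
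\]
It follows that $\kappa\eta\le 3Lc\eta+L^2\mu\{t\ge c\}$ for every $c>0$. Take $c=\min\{\kappa/(6L),\kappa/(2L^2)\}$.
\end{proof}

\section{Proof of Theorems \ref{thm:ball}, \ref{thm:kahler} and \ref{thm:lattices}}

We first attach a pluriharmonic function to almost every halfspace. We then show that some of these functions decay as fast as the Green's function. The three theorems are deduced from this at the end of the section.

To treat them together, we work on a Riemannian product $X=X_1\times X_2$, where $X_1$ is admissible and $X_2$ is complete and connected. For Theorems \ref{thm:ball} and \ref{thm:kahler}, the factor $X_2$ is a point. We assume that $\Ga$ acts freely and geometrically on $X$, each element acting as the product of a holomorphic isometry of $X_1$ and an isometry of $X_2$. We also assume that $\Ga$ acts geometrically on a median space $Y$.

Fix $x_0\in X$ and $o\in Y$. For each $y\in Y$ choose $\ga_y\in\Ga$ with $d(y,\ga_yo)$ uniformly bounded and $\ga_o=1$, and write
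\[
\hat y=\ga_yx_0=(y_1,y_2)\in X_1\times X_2.
\]
By Lemma \ref{lem:chains}, the map $y\mapsto\hat y$ is a quasi-isometry. Our last assumption is that there is $R_1$ such that for all $a,b\in Y$ and $w\in I(a,b)$,
\begin{equation}\label{eqn:star}
w_1\text{ is within distance $R_1$ of a geodesic }[a_1,b_1],\qquad d(a_2,w_2)\le d(a_2,b_2)+R_1.
\end{equation}
This is automatic if $X_2$ is a point. Indeed, by Lemma \ref{lem:chains} the point $\hat w$ lies on a uniform quasigeodesic from $\hat a$ to $\hat b$, and the Morse lemma applies.

Choose a nonnegative $\chi\in C_c^\infty(X)$ with $\sum_{\ga\in\Ga}\chi\circ\ga^{-1}=1$, and for $E\subset Y$ put
\[
\chi_E=\sum_{\ga:\ \ga o\in E}\chi\circ\ga^{-1}.
\]
For $0<\eps\le1$ let $T_\eps=\eps(\eps-\Delta)^{-1}$. This operator has a positive $\Ga$-invariant kernel. Since $X$ is stochastically complete, $T_\eps1=1$, and $\eps-\Delta$ is injective on bounded functions. Hence
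\[
\mu_x^\eps(E)=(T_\eps\chi_E)(x)
\]
defines a probability measure $\mu_x^\eps$ on $Y$, carried by the orbit $\Ga o$.

\begin{proposition}\label{prop:ph}
There is a sequence $\mu_{j,x}$ of finite convex combinations of the measures $\mu^\eps_x$, with coefficients independent of $x$, such that for almost every $H\in\HH$ the limit
\[
h_H(x)=\lim_{j\ra\infty}\mu_{j,x}(H)
\]
exists for all $x\in X$. The function $h_H:X\ra[0,1]$ is harmonic, is pluriharmonic on every slice $X_1\times\{x_2\}$, and satisfies $h_{\ga H}(\ga x)=h_H(x)$.
\end{proposition}

\begin{proof}
Let $F=(F_H)_{H\in\HH}$ be a measurable $\Ga$-equivariant family of functions or vector fields on $X$. Its {\em Poincar\'e series}
\[
\Theta F=\int_\HH F_H\,d\nu(H)
\]
descends, when it converges, to the closed manifold $X/\Ga$. For a family of functions, write $\<F\>=\int_{X/\Ga}\Theta F$. Call a smooth family {\em summable} if, for every $k$ and every compact $K\subset X$, the function $H\mapsto\|F_H\|_{C^k(K)}$ is bounded and $\nu$-integrable. For a summable family $W$ of vector fields we may differentiate under the integral, and the divergence theorem gives
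\begin{equation}\label{eqn:stokes}
\<\dv W\>=0.
\end{equation}

Near a given compact set, $\chi_H$ is constant unless $H$ separates two points of a certain finite subset of $\Ga o$. Such $H$ form a set of finite measure, so $(\nabla\chi_H)$ is summable. Fix $\eps$ and put $f_H=T_\eps\chi_H$ and $g_H=f_H-\chi_H$. Then $|g_H|\le1$ and
\[
\Delta f_H=\eps g_H,\qquad (\eps-\Delta)g_H=\Delta\chi_H.
\]
Thus $g_H=\eps^{-1}T_\eps\Delta\chi_H$, and $\Theta|g|\le\eps^{-1}\sup\Theta|\Delta\chi_H|<\infty$. Interior elliptic estimates bound $\|g_H\|_{C^k(K)}$ by a multiple of $\|g_H\|_{L^1(K')}+\|\Delta\chi_H\|_{C^k(K')}$, where $K'$ is a compact neighborhood of $K$. Therefore $g$ and $\nabla f$ are summable, and so are all the vector fields to which we apply (\ref{eqn:stokes}) below.

Taking $W=g\nabla f$, we get
\[
\eps\<g^2\>=-\big\<|\nabla g|^2+\nabla g\cdot\nabla\chi_H\big\>\le\tfrac14\big\<|\nabla\chi_H|^2\big\>.
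\]
Hence $\<(\Delta f)^2\>\le C\eps$, with $C$ independent of $\eps$. Let the subscripts $1,2$ indicate differentiation along $X_1,X_2$. The identity
\[
\Delta_1f\,\Delta_2f-|\nabla_1\nabla_2f|^2=\dv\big(\Delta_2f\,\nabla_1f-\tfrac12\nabla_2|\nabla_1f|^2\big)
\]
shows that $\<\Delta_1f\,\Delta_2f\>\ge0$, so $\<(\Delta_1f)^2\>\le C\eps$.

Let $\omega$ be the K\"ahler form of $X_1$ and $n=\dim_\C X_1$. From here on, $d$ and $d^c$ are taken along $X_1$, and $d^c$ is normalized so that $\Delta_1f$ is the sum of the eigenvalues of $dd^cf$ with respect to $\omega$. Write $|dd^cf|^2$ for the sum of their squares. If $n\ge2$, then
\[
n(n-1)\,d\big(d^cf\wedge dd^cf\wedge\omega^{n-2}\big)=\big((\Delta_1f)^2-|dd^cf|^2\big)\,\omega^n,
\]
so $(\Delta_1f)^2-|dd^cf|^2$ is the divergence of a summable family. If $n=1$, this difference is zero. In both cases
\begin{equation}\label{eqn:small}
\<|dd^cf|^2\>\le C\eps.
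\end{equation}

Equip $\HH\times X$ with a finite measure equivalent to $\nu\times\mathrm{vol}$. The functions $(H,x)\mapsto\mu_x^\eps(H)$ are bounded in $L^2$ of this measure. By weak compactness and Mazur's lemma, there are convex combinations $f^j_H(x)=\mu_{j,x}(H)$ of those with $\eps\le2^{-j}$ which converge in $L^2$ and, after passing to a subsequence, almost everywhere. As $0\le f_H^j\le1$ and $|\Delta f_H^j|\le2^{-j}$, the functions $f_H^j$ are uniformly Lipschitz. So for almost every $H$ they converge locally uniformly to a harmonic function $h_H$. By (\ref{eqn:small}) and convexity, $\sum_j\<|dd^cf^j|^2\><\infty$. Hence $dd^cf^j_H\ra0$ in $L^2_{loc}(X)$ for almost every $H$, and $dd^ch_H=0$. Equivariance passes to the limit.
\end{proof}

In what follows, constants may depend on the two actions and on the choices made above, but not on $j$ or on the points of $Y$ under consideration.

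\begin{lemma}\label{lem:shadow}
Let $a,v\in Y$. Every nonempty set $E\subset Y$ contains a point $y^*$ such that $w=m(a,v,y^*)$ satisfies
\[
\mu_{j,\hat a}(E)\le C\,G(a_1,w_1)\quad\text{for all }j.
\]
Here $G$ is the Green's function of $X_1$.
\end{lemma}

\begin{proof}
For $y\in E$ put $w(y)=m(a,v,y)$. By (\ref{eqn:star}), the point $w(y)_1$ is close to both $[a_1,v_1]$ and $[a_1,y_1]$. Choose $y^*\in E$ which minimizes $d(a_1,w(y)_1)$ up to an error of $1$, and put $p=w(y^*)_1$. As triangles in $X_1$ are thin, $p$ is within uniformly bounded distance of $[a_1,y_1]$ for every $y\in E$. We may assume that $d(a_1,p)$ is large, since otherwise $G(a_1,p)$ is bounded below.

Let $E_0\subset E$ be finite and nonempty. The function $\chi_{E_0}$ is supported in $U\times X_2$, where $U$ is the union of the open balls of a fixed radius about the points $y_1$, $y\in E_0$. Since $d(a_1,p)$ is large, $d(a_1,U)\ge1$. Let
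\[
\psi=\int G(\cdot,z)\,d\sigma(z)
\]
be the equilibrium potential of $\overline U$. Thus $\sigma$ is a positive measure on $\overline U$, $\psi\le1$ everywhere, and $\psi=1$ on $U$. As a function on $X$, the potential $\psi$ is superharmonic and dominates $\chi_{E_0}$. Hence $T_\eps\chi_{E_0}\le T_\eps\psi\le\psi$. By the second part of Theorem \ref{thm:ancona},
\[
\mu^\eps_{\hat a}(E_0)\le\psi(a_1)\le C\,G(a_1,p)\,\psi(p)\le C\,G(a_1,p).
\]
Now take the supremum over $E_0$ and pass to convex combinations.
\end{proof}

Fix $R_2$ such that every point of $X$ is within distance $R_2$ of some $\hat y$.

\begin{lemma}\label{lem:moment}
There is $C_1$ such that for all $a,b\in Y$ with $d(a_2,b_2)\le R_2$,
\[
\int_{\HH(a|b)}h_H(\hat a)\,d\nu\le C_1,\qquad \int_{\HH(a|b)}\big(1-h_H(\hat b)\big)\,d\nu\le C_1.
\]
\end{lemma}

\begin{proof}
By (\ref{eqn:trace}),
\[
\int_{\HH(a|b)}\mu_{j,\hat a}(H)\,d\nu=\int d(a,m(a,b,y))\,d\mu_{j,\hat a}(y)=\int_0^\infty\mu_{j,\hat a}(E_t)\,dt,
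\]
where $E_t=\{y:d(a,m(a,b,y))\ge t\}$. If $E_t$ is nonempty, Lemma \ref{lem:shadow} gives $\mu_{j,\hat a}(E_t)\le CG(a_1,w_1)$ for some $w\in I(a,b)$ with $d(a,w)\ge t$. By (\ref{eqn:star}) the distance $d(a_2,w_2)$ is bounded, so $d(a_1,w_1)$ grows at least linearly in $t$. By the first part of Theorem \ref{thm:ancona}, the last integral is uniformly bounded. Letting $j\ra\infty$ proves the first inequality.

For the second, note that $\nu\{H\in\HH(a|b):y\notin H\}=d(b,m(a,b,y))$, and repeat the argument with $a$ and $b$ interchanged.
\end{proof}

\begin{lemma}\label{lem:tight}
For all $c,L>0$ there is $\theta>0$ such that, whenever $d(w',w)\le L$,
\[
\nu\{H\in\HH(w'|w):\ 0<h_H(\hat w)<\theta\}<c.
\]
\end{lemma}

\begin{proof}
After translating by $\ga_w^{-1}$, we have to bound the measure of $\{H\in\HH(w'|w):0<h_H(x_0)<\theta\}$ for $w,w'$ in a fixed compact ball. For each pair $(w',w)$ this measure tends to zero with $\theta$. By (\ref{eqn:symdiff}) and compactness, the convergence is uniform.
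\end{proof}

We can now combine the two ingredients.

\begin{theorem}\label{thm:decay}
Let $q\in X_1$ be the first coordinate of $x_0$. There are a constant $C$, points $p_k\in X_1$ with $d(q,p_k)\ra\infty$, and positive pluriharmonic functions $\phi_k$ on $X_1$ such that
\[
\phi_k(q)\le C\,G(q,p_k)\,\phi_k(p_k).
\]
\end{theorem}

\begin{proof}
Fix an integer $k\ge1$. The constants below do not depend on $k$. Put $a=o$, so that $\hat a=x_0$ and $a_1=q$. Since $X_1$ is noncompact, we can choose $b\in Y$ with $d(a_2,b_2)\le R_2$ and with $D=d(a,b)$ as large as we wish.

We first find many halfspaces for which the values $h_H(x_0)$ are small and comparable. By Lemma \ref{lem:moment}, the halfspaces $H\in\HH(a|b)$ satisfying
\[
h_H(x_0)\le e^{-k}\quad\text{and}\quad h_H(\hat b)\ge\tfrac12
\]
have measure at least $D-C_1e^k-2C_1$, which exceeds $D/2$ for large $D$. By (\ref{eqn:harnack}), they satisfy $h_H(x_0)>e^{-C_2D}$ for a constant $C_2$. Put $\beta=1/(2C_2)$. By the pigeonhole principle, there is an integer $s$ with $k\le s<C_2D$ such that
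\begin{equation}\label{eqn:layer}
\nu\{H\in\HH(a|b):\ \eta<h_H(x_0)\le e\eta\}\ge\beta,\qquad\text{where }\eta=e^{-s-1}.
\end{equation}

We claim that the set in (\ref{eqn:layer}) has the form $\HH(u|v)$, up to a null set. Write $\mu_j=\mu_{j,x_0}$. For $t>0$, the set $\{H\in\HH(a|b):\mu_j(H)>t\}$ is the union of the sets $\bigcap_{y\in F}A_y$ over all finite $F\subset\Ga o$ with $\mu_j(F)>t$. Moreover, inside $\HH(a|b)$ and up to a null set,
\[
\{h_H(x_0)>t\}=\bigcup_{l\ge1}\,\bigcup_{J\ge1}\,\bigcap_{j\ge J}\{\mu_j(H)>t+1/l\}.
\]
By Lemma \ref{lem:lattice}, the sets $\{h_H(x_0)>e\eta\}$ and $\{h_H(x_0)>\eta\}$ therefore agree almost everywhere with $\HH(a|u)$ and $\HH(a|v)$, for some $u,v\in I(a,b)$. Replacing $u$ by $m(a,u,v)$, we may assume that $u\in I(a,v)$. Then $\HH(a|v)\setminus\HH(a|u)=\HH(u|v)$, which proves the claim.

Put $L=\beta+R$. By Lemma \ref{lem:chains}, we may replace $v$ by a point of $I(u,v)$ so that $\beta\le d(u,v)\le L$. This only makes $B=\HH(u|v)$ smaller. In particular, $B\subset\HH(a|b)$ and $\eta<h_H(x_0)\le e\eta$ for almost every $H\in B$.

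For large $j$, the inequalities $\eta\le\mu_j(H)\le3\eta$ hold on a subset of $B$ of measure at least $\beta/2$. Let $c$ be the constant of Proposition \ref{prop:overlap} for $\beta/2$ and $L$. Then the set
\[
E=\big\{y\in Y:\ \nu\{H\in B:y\in H\}\ge c\big\}
\]
satisfies $\mu_j(E)\ge c\eta$. By Lemma \ref{lem:shadow}, there is $y^*\in E$ such that $w=m(a,v,y^*)$ satisfies
\begin{equation}\label{eqn:eta}
c\,\eta\le C\,G(q,w_1).
\end{equation}
Put $w'=m(a,u,y^*)$, so that $d(w',w)\le L$. A halfspace $H\in B$ contains $v$ and contains neither $a$ nor $u$. If it also contains $y^*$, then it belongs to $\HH(w'|w)$ by the majority rule. These halfspaces have measure at least $c$, and for almost all of them $h_H$ is positive. By Lemma \ref{lem:tight}, we can choose one for which the conclusions of Proposition \ref{prop:ph} hold and
\[
h_H(x_0)\le e\eta,\qquad h_H(\hat w)\ge\theta.
\]

Define $p_k=w_1$ and $\phi_k=h_H(\cdot,a_2)$. Since $w\in I(a,b)$, the distance $d(a_2,w_2)$ is at most $R_1+R_2$. By (\ref{eqn:harnack}), we get $\phi_k(p_k)\ge\theta'$ for a constant $\theta'>0$. Together with $\phi_k(q)\le e\eta$ and (\ref{eqn:eta}), this gives the required inequality. Finally, $\phi_k(q)\le e^{-k}$ and $\phi_k(p_k)\ge\theta'$, so $d(q,p_k)\ra\infty$ by (\ref{eqn:harnack}).
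\end{proof}

It remains to deduce the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Suppose that a lattice $\Ga<\mathrm{PU}(n,1)$, $n\ge2$, acts geometrically on a median space $Y$. Lattices are finitely generated, so by Selberg's lemma we may assume that $\Ga$ is torsion-free.

If $\Ga$ is uniform, apply Theorem \ref{thm:decay} with $X=X_1=\B^n$ and $q=0$. By (\ref{eqn:green}) and (\ref{eqn:schwarz}),
\begin{equation}\label{eqn:final}
1-|p_k|^2\le C\,(1-|p_k|^2)^n,\qquad |p_k|\ra1.
\end{equation}
This is impossible for $n\ge2$.

The nonuniform case follows from known results. A nonuniform lattice is hyperbolic relative to its cusp subgroups, so these are undistorted \cite{DS}. Each of them contains an undistorted lattice of the $3$-dimensional Heisenberg group. On the other hand, $Y$ embeds isometrically in an $L^1$-space \cite{CDH}. Using Lemma \ref{lem:chains} and passing to asymptotic cones, we obtain a bi-Lipschitz embedding of the Heisenberg group, with its Carnot metric, in an $L^1$-space. Cheeger and Kleiner \cite{CK} proved that no such embedding exists.
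\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Let $X=X_1$ be the universal cover of the K\"ahler manifold; see Example \ref{ex:cover}. Let $\KK$ be the set of Martin kernels of $X$, that is, of locally uniform limits of functions $G(\cdot,z_i)/G(q,z_i)$ with $z_i\ra\infty$. It is a compact set of positive harmonic functions, and it is preserved by the maps $K\mapsto (K\circ\ga)/K(\ga q)$, $\ga\in\Ga$. If $z_i\ra\xi\in\partial X$, then by Theorem \ref{thm:ancona} the limit $K$ is $O(G(\cdot,q))$ near each point of $\partial X\setminus\{\xi\}$. So every $K\in\KK$ tends to zero at all points of $\partial X$ except possibly one.

We claim that some member of $\KK$ is pluriharmonic. Take $\phi_k$ and $p_k$ from Theorem \ref{thm:decay}. By (\ref{eqn:harnack}) and the maximum principle, $\phi_k\ge c\,\phi_k(p_k)G(\cdot,p_k)$ outside the unit ball about $p_k$, for a constant $c>0$. Hence
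\[
\frac{\phi_k}{\phi_k(q)}\ge\frac cC\cdot\frac{G(\cdot,p_k)}{G(q,p_k)}
\]
there. Passing to a subsequential limit, we obtain a pluriharmonic function $\phi$ and a kernel $K\in\KK$ with $t=\inf\phi/K>0$. The function $\phi-tK$ is harmonic and nonnegative, and $\inf(\phi-tK)/K=0$. By cocompactness and (\ref{eqn:harnack}), there are $\ga_i\in\Ga$ such that
\[
\frac{\phi\circ\ga_i}{K(\ga_iq)}-t\,\frac{K\circ\ga_i}{K(\ga_iq)}\ra0
\]
locally uniformly. Any subsequential limit $K_1\in\KK$ of $(K\circ\ga_i)/K(\ga_iq)$ is thus pluriharmonic, as claimed.

Let $\xi\in\partial X$ be such that $K_1$ tends to zero at all other boundary points. As $\Ga$ is nonelementary, some translate $K_2$ of $K_1$ tends to zero at $\xi$. Write $K_1=\operatorname{Re}F$, where $F:X\ra\C$ is holomorphic and nonconstant. Let $V$ be a connected component of a fiber of $F$. Since $K_1$ is a positive constant on $V$, the set $V$ can accumulate on $\partial X$ only at $\xi$. Hence $K_2|_V$ attains its maximum. By the maximum principle it is a positive constant, and so $V$ is compact.

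By the Stein factorization theorem for maps whose fibers have compact components \cite{Cartan}, $F$ factors through a proper surjective holomorphic map $X\ra\Sigma$ with connected fibers, where $\Sigma$ is a Riemann surface. These fibers are the maximal compact connected analytic subsets of $X$, so $\Ga$ permutes them. The induced holomorphic action on $\Sigma$ is properly discontinuous and cocompact. The surface $\Sigma$ is simply connected because $X$ is, and it carries a nonconstant holomorphic function with positive real part. Therefore $\Sigma$ is the unit disk.
\end{proof}

For products we use a theorem of Fioravanti and Sisto \cite{FS}: a finite product of bushy Gromov-hyperbolic geodesic spaces has a unique coarse median in the sense of \cite{Bowditch}, up to bounded distance. Here {\em bushy} means that every point is uniformly close to the center of an ideal triangle, which holds in all rank one symmetric spaces. The unique coarse median is given in each factor by the center of a geodesic triangle.

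\begin{proof}[Proof of Theorem \ref{thm:lattices}]
In view of \cite{CD}, we only have to prove the ``only if'' part. Suppose that a uniform lattice $\Ga<\mathbf G$ acts geometrically on a median space $Y$. We may assume that $\Ga$ is torsion-free. By \cite{CDH}, $\Ga$ has the Haagerup property. Hence so does $\mathbf G$, and each simple factor of $\mathbf G$ is locally isomorphic to some $\mathrm{SO}(k,1)$ or $\mathrm{SU}(n,1)$; see \cite{CCJJV}. The symmetric space $X$ of $\mathbf G$ is thus a product of rank one spaces.

Suppose that one of the factors is $X_1=\B^n$ with $n\ge2$, and let $X_2$ be the product of the others. The quasi-isometry $y\mapsto\hat y$ carries the median of $Y$ to a coarse median on $X$, which by \cite{FS} is at bounded distance from the standard one. If $w\in I(a,b)$, then $w=m(a,b,w)$. So in each factor, the coordinate of $\hat w$ is uniformly close to the geodesic between the coordinates of $\hat a$ and $\hat b$. This proves (\ref{eqn:star}). Theorem \ref{thm:decay} now gives (\ref{eqn:final}), a contradiction.
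\end{proof}

\section{Further remarks}\label{sec:remarks}

Conjecture \ref{conj} holds for actions on CAT(0) cube complexes by \cite{DP}. In that case the group is virtually a product of surface groups and a free abelian group. For median spaces one has to allow irreducible lattices in $\mathrm{PSL}(2,\R)^k$, because of \cite{CD}. Theorem \ref{thm:kahler} proves the conjecture for nonelementary hyperbolic groups, and Theorem \ref{thm:lattices} gives one more case.

\begin{proposition}
The fundamental group of a compact manifold covered by a bounded symmetric domain $\mathcal D$ acts geometrically on a median space if and only if $\mathcal D$ is a polydisk.
\end{proposition}

\begin{proof}
For polydisks this is a case of \cite{CD}. Conversely, apply Theorem \ref{thm:lattices} to a finite index subgroup contained in the identity component of $\operatorname{Aut}(\mathcal D)$. Every factor of $\mathcal D$ is then a real hyperbolic space, and the only Hermitian one is the disk.
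\end{proof}

\begin{remark}
The K\"ahler condition enters the proof of Theorem \ref{thm:decay} only through (\ref{eqn:small}). Without it, the same proof produces positive harmonic functions with the stated decay. For the median space which \cite{CD} associates with a real hyperbolic space, the model for these functions is the harmonic measure of a round disk in the sphere at infinity.
\end{remark}

\begin{remark}
The compactness of balls in $Y$ is used in Lemmata \ref{lem:lattice} and \ref{lem:tight} and in Proposition \ref{prop:overlap}. We do not know whether a uniform lattice in $\mathrm{PU}(n,1)$, $n\ge2$, can act properly and with bounded quotient on a median space which is not locally compact.
\end{remark}

\end{document}
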